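\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}

\title[Non-ergodic generic measures for the horocycle flow]{Every stratum of genus at least two has a non-ergodic generic measure for the horocycle flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}
The study of the horocycle flow on strata of translation surfaces has been guided by the theory of unipotent flows. Dani and Smillie \cite{DS} proved that every horocycle on a hyperbolic surface of finite area equidistributes for an ergodic measure. Ratner \cite{Ra} proved this for all unipotent flows on homogeneous spaces of finite volume, and Mozes and Shah \cite{MS} showed that a probability measure which is a limit of ergodic measures of such a flow is homogeneous. In strata, Eskin and Mirzakhani \cite{EM} and Eskin, Mirzakhani and Mohammadi \cite{EMM} obtained the analogues for the upper triangular group. For the horocycle flow alone, equidistribution theorems like Ratner's hold in certain loci of rank one \cite{EMaMo,BSW,CWY}. In the other direction, Chaika, Smillie and Weiss \cite{CSW} found orbits in $\cH(1,1)$ that do not equidistribute, and orbits that equidistribute for an ergodic measure whose support does not contain them. Chaika, Khalil and Smillie \cite{CKS} then found periodic horocycles in $\cH(2)$ that converge to a non-ergodic measure, and deduced that $\cH(2)$ also has orbits that do not equidistribute.

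This paper is about the possibility that these examples leave open: an orbit that does equidistribute, but for a measure that is not ergodic.

Let $\cH$ be a connected component of a stratum of area one translation surfaces of genus $g\geq 2$, and let $\mu_\cH$ be its Masur--Veech probability measure. Put $G=\SL_2(\R)$ and
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad A_T(x)=\frac1T\int_0^T\delta_{u_sx}\,ds.$$
By a Teichm\"uller curve we mean a closed $G$-orbit $\cM\subset\cH$. It carries an invariant probability measure $\mu_\cM$.

\begin{defin}
A probability measure $\mu$ on $\cH$ is \emph{generic} for the horocycle flow if there is a point $x$ such that $A_T(x)\to\mu$ in the weak-$*$ topology as $T\to\infty$.
\end{defin}

Ergodic measures are generic. As far as we know, no other generic measure has been found in any stratum. The periodic orbits of \cite{CKS} do not supply one, since there is no known way to make a single horocycle follow them one after another at every time scale.

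\begin{thm}\label{thm:intro}
Every component $\cH$ of genus at least two contains a Teichm\"uller curve $\cM$ such that, for every $0<c<1$, the non-ergodic measure
$$\mu_c=c\,\mu_\cM+(1-c)\,\mu_\cH$$
is generic for the horocycle flow.
\end{thm}

The last step of the proof, the steering, parallels the construction by Chaika and Masur \cite{CM} of an interval exchange with a non-ergodic generic measure. They have two renormalization loops, each of which pulls the statistics of an orbit segment toward one of two ergodic measures. The pulls tend to zero but are not summable. Playing the loops against each other holds the statistics at an interior point, and a nested intersection gives an orbit that has these statistics at every scale. Here the Veech group of $\cM$ replaces Rauzy induction, and the $k$th pull has size about $k^{-1/2}$.

The idea that fluctuations of the Kontsevich--Zorich cocycle divide a horocycle between a Teichm\"uller curve and the rest of the stratum is due to \cite{CKS}. Gaussian laws for these fluctuations are studied in \cite{AF}. We take the one we need from the theory of random matrix products, using Furstenberg's discretization as Eskin and Matheus \cite{EMa} do. The part of the horocycle that leaves the curve is handled with a spectral gap theorem of Li \cite{Li} and an extremality argument like that of Forni \cite{Fo}.

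\textbf{Remark:}
Theorem~\ref{thm:main} below gives more. The set of limit points of $A_T(x)$ can be any closed subsegment of $\{\mu_c:0\le c\le1\}$, and every $\mu_c$ is a limit of periodic horocycles. So the two conclusions of \cite{CKS} hold in every component, and the weight $c$ can be prescribed. There are also dense horocycles that equidistribute for $\mu_\cM$. We neither use nor prove the convergence of $g_t$-pushes of a fixed horocycle arc.

\section{Renormalization by the Veech group}

We use the terminology of \cite{EMM}. Period coordinates near a surface $x_0$ with set of zeros $\Sigma$ take values in $H^1(x_0,\Sigma;\R)\otimes\R^2$. Let $p$ be the map from relative to absolute cohomology. In these coordinates the cone over an affine invariant submanifold $\cN$ is locally a finite union of subspaces $E'\otimes\R^2$, and the \emph{rank} of $\cN$ is $\frac12\dim p(E')$. The affine probability measure $\mu_\cN$ is ergodic for $G$, and hence for $u_s$ by the Mautner phenomenon.

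\begin{thm}[{\cite{EM}, \cite[Propositions 2.13 and 2.16]{EMM}}]\label{thm:EMM}
\leavevmode
\begin{enumerate}
\item A probability measure on $\cH$ that is invariant under all $g_t$ and $u_s$ is a countable convex combination of measures $\mu_\cN$.
\item Let $\cN$ be a proper affine invariant submanifold or the empty set. There is a function $f:\cH\setminus\cN\to[1,\infty)$, bounded on compact sets, whose sublevel sets are relatively compact in $\cH\setminus\cN$, and there are $t_0,b>0$ such that
$$\int_{\SO(2)}f(g_tkx)\,dk\leq f(x)+b\qquad(x\in\cH\setminus\cN,\ t>t_0).$$
\end{enumerate}
\end{thm}

Let $\cM=Gx_0$ be a Teichm\"uller curve and let $\omega$ be the period class of $x_0$. Let $E$ be the plane spanned by the two components of $\omega$. Let $W\subset H^1(x_0;\R)$ be the symplectic complement of $p(E)$, and put $V=p^{-1}(W)$.

Fix a torsion free subgroup of finite index in the affine group of $x_0$ that fixes $\Sigma$ pointwise. The derivative identifies it with a lattice $\Gamma\subset G$. If $f_\gamma$ is the affine map with derivative $\gamma$, we let $\gamma$ act on $V$ and on $W$ by $(f_\gamma^{-1})^*$. It acts trivially on $\ker p$. We will assume that
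\begin{gather}
\text{$\Gamma$ has Zariski dense image in $\SL_2(\R)\times\Sp(W)$,}\tag{A}\label{A}\\
\text{every proper affine invariant submanifold containing $\cM$ has rank one.}\tag{B}\label{B}
\end{gather}

\begin{lem}\label{lem:exists}
All Teichm\"uller curves outside a finite union of proper affine invariant submanifolds of $\cH$ satisfy \eqref{A} and \eqref{B}. In particular such curves exist.
\end{lem}
\begin{proof}
This is contained in the work of Eskin, Filip and Wright. By \cite[Theorems 1.2 and 1.3]{EFW} (see also Corollary 1.4 there), outside such a union the algebraic hull of the Kontsevich--Zorich cocycle of $\cM$ on absolute cohomology is $\Sp(p(E))\times\Sp(W)$. The hull lies in the Zariski closure of the monodromy \cite[Theorem 1.1]{EFW}, and $p(E)$ is isomorphic to $\R^2$ as a representation of $\Gamma$. The product is connected, so passing to finite index is harmless and \eqref{A} follows. By \cite[Theorem 1.5]{EFW} only finitely many affine invariant submanifolds have rank at least two. Adding the proper ones to the union gives \eqref{B}. The union is closed and proper, and square-tiled surfaces are dense.
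\end{proof}

Choose a linear complement to $\ker p$ in $V$ and identify it with $W$. It need not be $\Gamma$-invariant. Give $W$ a Euclidean norm compatible with its symplectic form, and extend the norm to $V$ so that $W\perp\ker p$. For $v\in V$ we always write $w=p(v)$.

Distances $d$ are measured in the Finsler metric of \cite[Section 2.2.2]{AGY} on the stratum of surfaces of arbitrary area. The norm of a tangent vector $\beta$ is $\sup_e|\beta(e)|/\mathrm{length}(e)$, the supremum being over saddle connections. It is continuous, and its definition gives
\begin{equation}\label{eq:metric}
d(hx,hx')\leq\|h\|^2d(x,x'),\qquad d(\exp(Y)x,x)\leq\|Y\|
\end{equation}
for $h\in G$ and $Y\in\mathfrak{sl}_2(\R)$. Since $f_\gamma$ permutes the saddle connections of $x_0$ and changes their lengths by a factor of at most $\|\gamma\|$, the norm of $\gamma^{\pm1}$ on $V$ is at most $C\|\gamma\|$. Throughout, $C$ is a constant whose value may change from line to line.

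We now describe the horocycles we use. Write $x_0+\beta$ for the endpoint of the lift of the segment $[\omega,\omega+\beta]$ to the space of marked surfaces, when the lift exists. Fix $\epsilon_0>0$ such that the surfaces $x_0+\beta$ with $\beta\in V\otimes\R^2$ and $|\beta|\leq\epsilon_0$ lie in one period chart. On this compact set the Finsler norm is comparable to the Euclidean norm.

A \emph{state} is a pair $z=(a,v)\in\R^2\times V$ with $a\neq0$ and $w\neq0$. The group $\Gamma$ acts diagonally on states. Let $\Omega$ be the set of $\Gamma$-translates of states with $|a||v|\leq\epsilon_0$. For $z\in\Omega$ put
$$Z(z)=x_0+v\otimes a.$$
Applying $\gamma\in\Gamma$ to the path from $x_0$ to $x_0+v\otimes a$, and changing the marking by $f_\gamma$, gives the path from $x_0$ to $x_0+\gamma v\otimes\gamma a$. So $Z$ is defined on all of $\Omega$, and
\begin{equation}\label{eq:equiv}
Z(\gamma z)=\gamma Z(z).
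\end{equation}
The surface $Z(z)$ has area one because $w$ is symplectically orthogonal to $p(E)$.

Put $t=t(z)=-\log|a|$. Let $k_a$ be the rotation with $k_aa=|a|e_1$, and put
$$h_a=g_tk_a,\qquad X(z)=h_aZ(z).$$
Let $s$ be a standard Cauchy random variable and define
$$m(z)=\text{the law of }\ g_tu_sk_aZ(z)=u_{e^{2t}s}X(z).$$
Thus $m(z)$ is an average over a horocycle at scale $e^{2t}$. From the definition,
\begin{equation}\label{eq:flow}
(g_r)_*m(a,v)=m(e^{-r}a,e^rv).
\end{equation}
The matrix $g_tu_sk_a$ is the unique $h(a,\eta)\in G$ that takes $a$ to $e_1$ and the line $\eta=k_a^{-1}\R(-s,1)$ to $\R e_2$. The law of $\eta$ is the rotation invariant probability measure $\nu$ on $\PP(\R^2)$. Since $h(\gamma a,\eta)\gamma=h(a,\gamma^{-1}\eta)$, equation \eqref{eq:equiv} shows that
\begin{equation}\label{eq:image}
m(\gamma z)\text{ is the image of }(\gamma^{-1})_*\nu\text{ under }\eta\mapsto h(a,\eta)Z(z).
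\end{equation}
So all states in one $\Gamma$-orbit describe pieces of the same horocycle.

By Lemma~\ref{lem:exists}, Theorem~\ref{thm:intro} is a special case of the next statement.

\begin{thm}\label{thm:main}
Let $\cM\subset\cH$ be a Teichm\"uller curve satisfying \eqref{A} and \eqref{B}.
\begin{enumerate}
\item For all $0\leq c_1\leq c_2\leq1$ there is $x\in\cH$, with dense horocycle orbit, such that the set of limit points of $A_T(x)$ as $T\to\infty$ is $\{\mu_c:c_1\leq c\leq c_2\}$. The set of limit points as $T\to-\infty$ is the same.
\item For every $c\in[0,1]$ the measure $\mu_c$ is a limit of uniform measures on periodic horocycles.
\end{enumerate}
\end{thm}

\subsection{Outline of the proof}

We attach to each state a number $D(z)$. It compares the size of $w$ with the growth that $w$ typically undergoes while $a$ is renormalized to unit length. The first step, Proposition~\ref{prop:conv}, shows that $m(z)$ is close to $\mu_c$, where $c$ is an explicit function of $D(z)/\sqrt{t(z)}$. It rests on Proposition~\ref{prop:mass}, which computes the mass that stays near $\cM$, and Proposition~\ref{prop:inv}, which provides invariance under $g_t$. Both are proved by running a random walk on $\Gamma$.

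The second step is in Section~\ref{sec:point}. There we find two kinds of moves in $\Gamma$, one raising $D$ and one lowering it, and choose between them so that $D/\sqrt t$ follows a prescribed course along a single $\Gamma$-orbit.

\subsection{The random walk}

The discretization of Brownian motion due to Furstenberg \cite{Fu} and Lyons and Sullivan \cite{LS} gives a probability measure $\zeta$ on $\Gamma$, whose support generates $\Gamma$ as a semigroup, such that
$$\nu=\sum_\gamma\zeta(\gamma)(\gamma^{-1})_*\nu,\qquad\sum_\gamma\zeta(\gamma)\|\gamma\|^{\alpha_0}<\infty\quad\text{for some }\alpha_0>0.$$
For non-uniform lattices the moment bound is proved by Deroin and Dujardin \cite[Section 2]{DD}.

Let $\gamma_1,\gamma_2,\dots$ be independent with law $\zeta$, and let $\cF_n$ be the $\sigma$-algebra generated by the first $n$ of them. Let $B_n\geq1$ be the largest of the norms of $\gamma_n^{\pm1}$ on $\R^2$ and on $V$, so that $\E B_n^{\alpha_0}<\infty$. For a state $z$ put
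$$z_n=(a_n,v_n)=\gamma_n\cdots\gamma_1z,\qquad y_n=(\log|a_n|,\log|w_n|),\qquad\xi_n=(\R a_n,\R w_n).$$
The point $\xi_n$ lies in $\Xi=\PP(\R^2)\times\PP(W)$. If $z\in\Omega$ then, by \eqref{eq:image}, $m(z_n)$ is a martingale of probability measures. Hence
\begin{equation}\label{eq:stop}
m(z)=\E\,m(z_\tau)\quad\text{for every almost surely finite stopping time }\tau.
\end{equation}

By \eqref{A} we have a Zariski dense random walk with an exponential moment on the split semisimple group $\SL_2(\R)\times\Sp(W)$. The two coordinates of $y_n-y_0$ are linearly independent linear forms in its Iwasawa cocycle, and $\Xi$ is a quotient of its flag variety. We use three known facts about such walks. All are uniform in the initial state.

\begin{enumerate}
\item[(R1)] There is $\ell=(\ell_1,\ell_2)$ with positive entries such that $y_n-y_0-n\ell$ is within a bounded distance of a martingale that starts at $0$ and whose $j$th increment has size at most $C(1+\log B_j)$.
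\item[(R2)] The vector $(y_n-y_0-n\ell)/\sqrt n$ converges in law to a non-degenerate centered Gaussian on $\R^2$.
\item[(R3)] For every $L>0$ there are $C_L,\kappa>0$ and $\rho_L<1$ such that
$$\big|\E\,e^{i\theta\cdot y_n}\psi(\xi_n)\big|\leq C_L(1+|\theta|)^\kappa\rho_L^n\,\|\psi\|_{C^{1/2}}$$
for all $n$, all $\theta\in\R^2$ with $|\theta|\geq1/L$, and all $\frac12$-H\"older functions $\psi$ on $\Xi$.
\end{enumerate}

For (R1) and (R2) see \cite[Parts II and III]{BQ}. The martingale is obtained by recentering the cocycle by a continuous coboundary. Statement (R3) is a bound for the powers of the twisted transfer operator on a space of H\"older functions of small exponent. For $\theta$ in a compact set not containing $0$ it holds because this operator is continuous in $\theta$ and has spectral radius less than one \cite[Part IV]{BQ}. For large $|\theta|$ it is Li's uniform spectral gap, in the quantitative form proved in \cite[Section 4]{Li}.

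Put $\lambda=\ell_2/\ell_1$ and
$$D(z)=\log|w|+\lambda t(z),\qquad S(z)=\log(|a||w|),\qquad R(z)=|v|/|w|,$$
so that
\begin{equation}\label{eq:SDt}
S=D-(1+\lambda)t.
\end{equation}
Write $D_n=D(z_n)$ and $S_n=S(z_n)$. Then $D_n$ has drift zero and $S_n$ has drift $(1+\lambda)\ell_1$. By (R2) there is $\sigma>0$ such that $(D_n-D_0)/(\sigma\sqrt{\ell_1n})$ converges in law to a standard Gaussian. We denote the standard Gaussian distribution function by $\Phi$.

By (R1) and Doob's inequality,
\begin{equation}\label{eq:doob}
\E\max_{j\leq n}|y_j-y_0-j\ell|^2\leq Cn.
\end{equation}
Let $Y_n$ be either $S_n-S_0$ or $\log(|w_n|/|w_0|)$. By (R1) there is $k$ with $\E Y_k\geq1$ for every initial state. The inequality $e^{-\alpha Y}\leq1-\alpha Y+\alpha^2Y^2e^{\alpha|Y|}$ and the moment bound give $\E e^{-\alpha Y_k}\leq1-\alpha/2$ for small $\alpha>0$. By the Markov property $\E e^{-\alpha Y_n}$ decays exponentially. For $j<n$ put
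$$Q_{j,n}=B_{j+1}B_n^2\,|w_j|/|w_n|.$$
Using H\"older's inequality, we can now fix $\alpha\in(0,1)$ and $\rho<1$ such that
\begin{equation}\label{eq:moments}
\E e^{-\alpha(S_n-S_0)}\leq C\rho^n,\qquad\E(Q_{j,n}^{2\alpha}\mid\cF_j)\leq C\rho^{2(n-j)}.
\end{equation}

The next lemma controls the relative periods, and the amount by which the walk overshoots a given level.

\begin{lem}\label{lem:ratio}
There is $C$ such that the following hold for every state $z$.
\begin{enumerate}
\item $\E R(z_n)^\alpha\leq C\rho^nR(z)^\alpha+C$ for all $n$.
\item Let $\delta>|a||w|$, and let $\tau$ be the first $n$ with $|a_n||w_n|\geq\delta$. Then $\tau$ is almost surely finite and $\E(|a_\tau||v_\tau|/\delta)^\alpha\leq CR(z)^\alpha$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\Gamma$ fixes $\ker p$ pointwise, $|v_{j+1}|\leq|v_j|+B_{j+1}|w_j|$. Hence for $n\geq1$
\begin{equation}\label{eq:Rn}
B_n^2R(z_n)\leq R(z)Q_{0,n}+\sum_{j<n}Q_{j,n}.
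\end{equation}
Raising this to the power $\alpha<1$ and using \eqref{eq:moments} gives (1).

The time $\tau$ is finite because $S_n$ has positive drift. On the event $\tau=n$ we have $|a_n||w_n|\leq\delta B_n^2$, so \eqref{eq:Rn} gives
$$(|a_n||v_n|/\delta)^\alpha\leq(2R(z))^\alpha\sum_{j<n}Q_{j,n}^\alpha.$$
Choose $\alpha'>0$ with $\E B_1^{4\alpha'}\leq\rho^{-1}$. If $j<n=\tau$ then $e^{S_j}<\delta\leq e^{S_j}\prod_{j<i\leq n}B_i^2$. Therefore
$$1_{\{\tau=n\}}\leq H_j\prod_{j<i\leq n}B_i^{2\alpha'},\qquad\text{where }H_j=1_{\{S_j<\log\delta\}}(e^{S_j}/\delta)^{\alpha'}.$$
Conditioning on $\cF_j$ and using Cauchy--Schwarz, we get $\E(1_{\{\tau=n\}}Q_{j,n}^\alpha)\leq C\rho^{(n-j)/2}\,\E H_j$. After summing over $n>j$, it remains to bound $\sum_j\E H_j$.

By \eqref{eq:moments}, $\sum_k\Pr(S_k-S_0\leq1)\leq C$ for every initial state. Applying the strong Markov property at the first visit, we see that the expected number of visits of $S_j$ to any interval of length one is at most $C$. So $\sum_j\E H_j\leq C\sum_{i\geq0}e^{-\alpha'i}$.
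\end{proof}

\subsection{Convergence of horocycle averages}

\begin{defin}
Let $q\in[-\infty,\infty]$. A sequence of states is a \emph{$q$-sequence} if along it $t\to\infty$, $R$ is bounded, $D=o(t)$, and $-D/(\sigma\sqrt t)\to q$.
\end{defin}

We suppress the index of the sequence, so subscripts continue to refer to the random walk. By \eqref{eq:SDt}, $|a||v|\to0$ along a $q$-sequence, so its terms are eventually in $\Omega$.

\begin{lem}\label{lem:exit}
Fix $\delta>0$ and let $\tau$ be as in Lemma~\ref{lem:ratio}. Along a $q$-sequence,
$$\Pr\big(t(z_\tau)\leq0\big)\to\Phi(q).$$
\end{lem}
\begin{proof}
Let $n=\lfloor t/\ell_1\rfloor$, where $t=t(z)$. We have $S_0=-(1+\lambda+o(1))t$, so \eqref{eq:doob} shows that $\tau/n\to1$ in probability. Apply \eqref{eq:doob} to the walk started at time $\lfloor(1-\epsilon)n\rfloor$. It shows that, for large $n$ and outside an event of probability $C\sqrt\epsilon$, the oscillation of $D_j$ over $|j-n|\leq\epsilon n$ is at most $\epsilon^{1/4}\sqrt n$. Thus $(D_\tau-D_n)/\sqrt n\to0$ in probability, and $(D_\tau-D_0)/(\sigma\sqrt t)$ converges in law to a standard Gaussian. By \eqref{eq:SDt}, $t(z_\tau)\leq0$ exactly when
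$$\frac{D_\tau-D_0}{\sigma\sqrt t}\leq\frac{S_\tau-D_0}{\sigma\sqrt t}.$$
The variables $S_\tau$ are tight by Lemma~\ref{lem:ratio}(2), so the right side tends to $q$ in probability.
\end{proof}

\begin{lem}\label{lem:avoid}
Let $\cN$ be a proper affine invariant submanifold or the empty set. For every compact $K_0\subset\cH\setminus\cN$ and $\epsilon>0$ there is a compact $K\subset\cH\setminus\cN$ such that $\Pr(g_tu_sx\in K)\geq1-\epsilon$ for all $x\in K_0$ and $t\geq0$, where $s$ is standard Cauchy.
\end{lem}
\begin{proof}
With a uniformly distributed rotation in place of $u_s$, this follows from Theorem~\ref{thm:EMM}(2) and Markov's inequality when $t>t_0$, and from compactness when $t\leq t_0$. Write $u_s=b_sk$, with $b_s$ lower triangular and $k$ a rotation whose angle is uniform in an interval of length $\pi$. For $s$ bounded and $t\geq0$ the matrices $g_tb_sg_{-t}$ lie in a compact subset of $G$. Since $g_tu_s=(g_tb_sg_{-t})g_tk$ and $\cN$ is $G$-invariant, the lemma follows.
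\end{proof}

\begin{prop}\label{prop:mass}
Let $m_\infty$ be a weak-$*$ limit of $m(z)$ along a $q$-sequence. Then $m_\infty$ is a $u_s$-invariant probability measure, $m_\infty(\cM)=\Phi(q)$, and $m_\infty(\cN\setminus\cM)=0$ for every proper affine invariant submanifold $\cN$.
\end{prop}
\begin{proof}
The surfaces $k_aZ(z)$ lie in a compact set, so the measures $m(z)$ are tight by Lemma~\ref{lem:avoid} applied to the empty set. The limit is $u_s$-invariant because the scale $e^{2t}$ tends to infinity. Put $c=\Phi(q)$. It now suffices to prove
\begin{equation}\label{eq:two}
m_\infty(\cM)\geq c,\qquad m_\infty\big(\cH\setminus(\cM\cup\cN)\big)\geq1-c.
\end{equation}
Let $\epsilon>0$. By Lemma~\ref{lem:ratio}(2) there is $L$, independent of $\delta$, such that far enough along the sequence the event
$$\mathcal G=\{|a_\tau||v_\tau|\leq L\delta\}$$
has probability at least $1-\epsilon$. Enlarge $L$ so that $\Pr(|s|\leq L)\geq1-\epsilon$, and take $\delta<\epsilon_0/L$.

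Suppose that $\mathcal G$ holds and $t(z_\tau)\leq0$. For $|s|\leq L$ the matrix $h=g_{t(z_\tau)}u_sk_{a_\tau}$ has norm at most $(1+L)|a_\tau|$. The path $h(x_0+r\,v_\tau\otimes a_\tau)$, $0\leq r\leq1$, joins a point of $\cM$ to $hZ(z_\tau)$ and has velocity $v_\tau\otimes e_1$. Since $h$ shortens saddle connections by a factor of at most $\|h\|$, the speed is at most $C\|h\||v_\tau|\leq C(1+L)L\delta$. So $m(z_\tau)$ gives mass at least $1-\epsilon$ to the closed $C(1+L)L\delta$-neighborhood of $\cM$. By \eqref{eq:stop} and Lemma~\ref{lem:exit}, $m_\infty$ gives this neighborhood mass at least $(c-\epsilon)(1-\epsilon)$. Letting $\delta\to0$ and then $\epsilon\to0$ proves the first inequality in \eqref{eq:two}.

For the second, note that near $x_0$ the set $\cM\cup\cN$ lies in finitely many subspaces $E'\otimes\R^2$ through $\omega$, and $p(E')=p(E)$ for each of them by \eqref{B}. If $\omega+v\otimes a$ is in such a subspace and $a\neq0$, then $v\in E'$ and so $w\in p(E)\cap W=0$. Hence for small $\delta$ the compact set
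$$K_0=\{k(x_0+v\otimes a):k\in\SO(2),\ |a|=1,\ |w|\geq\delta,\ |v|\leq L\delta\}$$
is disjoint from $\cM\cup\cN$. Fix such a $\delta$. Apply Lemma~\ref{lem:avoid} to $\cM$ and to $\cN$, and let $K$ be the intersection of the two compact sets obtained. If $\mathcal G$ holds and $t(z_\tau)>0$, then $k_{a_\tau}Z(z_\tau)\in K_0$ and so $m(z_\tau)(K)\geq1-2\epsilon$. By \eqref{eq:stop} and Lemma~\ref{lem:exit}, $m_\infty(K)\geq(1-c-\epsilon)(1-2\epsilon)$. Since $K$ misses $\cM\cup\cN$, this completes the proof.
\end{proof}

We turn to invariance under $g_r$. Because (R3) concerns lines and not vectors, we average over signs and put
$$\bar m(a,v)=\tfrac14\sum m(\pm a,\pm v).$$
Fix a compactly supported Lipschitz function $\varphi$ on $\cH$ with $|\varphi|\leq1$, and let $\Theta(z)=\int\varphi\,d\bar m(z)$. For $w\in W$ the number $\Theta(a,w)$ depends only on $\xi=(\R a,\R w)$ and $y=(\log|a|,\log|w|)$. Constants may now depend on $\varphi$.

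\begin{lem}\label{lem:holder}
Consider states with $|a|\leq1$ and $|v|\leq\epsilon_0$.
\begin{enumerate}
\item $|\Theta(a,v)-\Theta(a,w)|\leq C|v|$.
\item On the region $|a|\geq e^{-t'}$, the function $\Theta(a,w)$ is $\frac12$-H\"older in $(\xi,y)$ with constant $Ce^{t'}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), fix $\eta$ and apply $h(a,\eta)$ to the segment from $Z(a,w)$ to $Z(a,v)$. The resulting path has velocity $(v-w)\otimes e_1$. The class $v-w$ is in $\ker p$, so its value on a saddle connection depends only on the endpoints and has size at most $C|v|$. On the support of $\varphi$ the lengths of saddle connections are bounded below. So the derivative of $\varphi$ along the path has size at most $C|v|$. Now integrate over $\eta$ and average over signs.

For (2), the surface $k_aZ(a,w)$ is a Lipschitz function of $(a/|a|,w/|w|,y)$, with a uniform constant. By \eqref{eq:metric}, for $t,\tilde t\in[0,t']$,
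$$|\varphi(g_tu_sx)-\varphi(g_{\tilde t}u_s\tilde x)|\leq C|t-\tilde t|+C\min\{1,e^{2t'}(1+s^2)d(x,\tilde x)\}.$$
The mean of $\min\{1,b(1+s^2)\}$ for the Cauchy law is at most $C\sqrt b$. Since $|\Theta|\leq1$, this gives (2).
\end{proof}

\begin{prop}\label{prop:inv}
Every weak-$*$ limit of $\bar m(z)$ along a $q$-sequence is invariant under all $g_r$.
\end{prop}
\begin{proof}
Fix $r$ and let $z'=(e^{-r}a,e^rv)$. By \eqref{eq:flow} we must show that $\Theta(z')-\Theta(z)\to0$. Fix a large $L$, let $\kappa$ and $\rho_L$ be given by (R3), and choose $0<\epsilon<\frac12$ with
\begin{equation}\label{eq:eps}
2\epsilon(4\kappa+9)<|\log\rho_L|/(2\ell_1).
\end{equation}
Let $t=t(z)$ and $n=\lfloor(1-\epsilon)t/\ell_1\rfloor$. Since $D(z)=o(t)$, \eqref{eq:doob} shows that $y_n/t\to(-\epsilon,-\epsilon\lambda)$ in probability. By Lemma~\ref{lem:ratio}(1) it follows that $|v_n|\to0$ in probability.

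Take a $1$-Lipschitz function $\R^2\to[0,1]$ that is supported in the rectangle
$$[-2\epsilon t,-\epsilon t/2]\times[-2\epsilon\lambda t,-\epsilon\lambda t/2]$$
and equals $1$ at the points of the rectangle at distance at least $1$ from its boundary. Let $F(\xi,y)$ be its product with $\Theta(a,w)$, extended by zero. For large $t$, Lemma~\ref{lem:holder}(2) shows that $F$ is $\frac12$-H\"older on $\Xi\times\R^2$ with constant $\Lambda=Ce^{2\epsilon t}$. Put
$$f(y)=\E F(\xi_n,y_n+y).$$
This function is integrable, bounded by $1$, and $\frac12$-H\"older with constant $\Lambda$. Replacing $z$ by $z'$ leaves $\xi_n$ unchanged and adds $(-r,r)$ to $y_n$. So \eqref{eq:stop} at time $n$ and Lemma~\ref{lem:holder}(1) give
\begin{equation}\label{eq:Thetaf}
\Theta(z)=f(0,0)+o(1),\qquad\Theta(z')=f(-r,r)+o(1).
\end{equation}

Take Fourier transforms in $y$. We have $\hat f(\theta)=\E\,e^{i\theta\cdot y_n}\hat F(\xi_n,\theta)$, and $\|\hat F(\cdot,\theta)\|_{C^{1/2}}\leq Ct^2\Lambda$. By (R3),
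$$|\hat f(\theta)|\leq CC_L(1+|\theta|)^\kappa\rho_L^n\,t^2\Lambda\qquad\text{for }|\theta|\geq1/L.$$
Fix a Schwartz function $\chi$ on $\R^2$ whose Fourier transform is $1$ on $|\theta|\leq1$ and $0$ on $|\theta|\geq2$, and let $\chi_b(y)=b^{-2}\chi(y/b)$. The Fourier transform of $\chi_{\Lambda^{-4}}-\chi_L$ is supported in $1/L\leq|\theta|\leq2\Lambda^4$. So Fourier inversion gives
$$\|f*\chi_{\Lambda^{-4}}-f*\chi_L\|_\infty=O_L\big(t^2\Lambda^{4\kappa+9}\rho_L^n\big),$$
which tends to $0$ by \eqref{eq:eps}. H\"older continuity gives $\|f-f*\chi_{\Lambda^{-4}}\|_\infty\leq C/\Lambda\to0$. Finally $|f|\leq1$ implies $\|\nabla(f*\chi_L)\|_\infty\leq C/L$, with $C$ depending only on $\chi$. Together with \eqref{eq:Thetaf}, these three bounds show that
$$\limsup|\Theta(z')-\Theta(z)|\leq C|r|/L.$$
As $L$ was arbitrary, the proposition follows.
\end{proof}

\begin{prop}\label{prop:conv}
Along every $q$-sequence, $m(z)\to\mu_{\Phi(q)}$.
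\end{prop}
\begin{proof}
The four sequences $(\pm a,\pm v)$ are $q$-sequences. Pass to a subsequence along which all four sequences of measures converge, and let $m_\infty$ and $\bar m_\infty$ be the limits of $m(z)$ and $\bar m(z)$. By Propositions~\ref{prop:mass} and \ref{prop:inv} and Theorem~\ref{thm:EMM}(1), $\bar m_\infty$ is a countable convex combination of measures $\mu_\cN$. The measure $m_\infty$ is $u_s$-invariant and $m_\infty\leq4\bar m_\infty$. Each $\mu_\cN$ is ergodic for $u_s$, so $m_\infty$ is also such a combination. If $\cN\neq\cM$ then $\mu_\cN(\cN\setminus\cM)=1$. So by Proposition~\ref{prop:mass} only $\mu_\cM$ and $\mu_\cH$ occur, and the weight of $\mu_\cM$ is $\Phi(q)$.
\end{proof}

\section{Steering to a generic point}\label{sec:point}

We first replace the Cauchy averages by averages over segments.

\begin{lem}\label{lem:segments}
Fix $L>1$. For each term $z$ of a $q$-sequence let $I\subset[-Le^{2t},Le^{2t}]$ be an interval of length at least $e^{2t}/L$. Then
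$$\frac1{|I|}\int_I\delta_{u_sX(z)}\,ds\to\mu_{\Phi(q)}.$$
\end{lem}
\begin{proof}
Let $\varphi\in C_c(\cH)$ and put
$$\psi_z(\eta)=\varphi\big(h(a,\eta)Z(z)\big)-\int\varphi\,d\mu_{\Phi(q)}.$$
Let $\psi$ be a weak-$*$ limit point of the $\psi_z$ in $L^\infty(\nu)$. A fixed $\gamma\in\Gamma$ changes $t$, $D$ and $\log R$ by bounded amounts, so $\gamma z$ is also a $q$-sequence. By \eqref{eq:image} and Proposition~\ref{prop:conv}, $\int\psi\,d\gamma_*\nu=0$ for every $\gamma\in\Gamma$.

By a theorem of Furstenberg (see \cite[Part I]{BQ}), the martingale $(\gamma_1^{-1}\cdots\gamma_n^{-1})_*\nu$ converges almost surely to a point mass, say at $\eta_\infty$. Its $n$th term is then the conditional law of $\eta_\infty$ given $\cF_n$. So $\E(\psi(\eta_\infty)\mid\cF_n)=0$ for all $n$, and $\psi(\eta_\infty)=0$ almost surely. The law of $\eta_\infty$ is $\nu$, so $\psi=0$.

Thus the bounded sequence $\psi_z$ tends to $0$ weak-$*$, and so $\int\psi_zf\,d\nu\to0$ uniformly for $f$ in a compact subset of $L^1(\nu)$. Let $J=e^{-2t}I$. In the coordinate $\eta=k_a^{-1}\R(-s,1)$, the average over $I$ has density $\pi(1+s^2)1_J(s)/|J|$ with respect to $\nu$. These densities lie in a compact subset of $L^1(\nu)$, since they depend continuously on $k_a$ and the endpoints of $J$.
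\end{proof}

The moves in the next lemma play the part of the left and right loops of \cite{CM}.

\begin{lem}\label{lem:moves}
There are $R_*\geq1$ and a finite set $\Gamma_*\subset\Gamma$ such that, for every state $z$ with $R(z)\leq R_*$, there are $\gamma_+,\gamma_-\in\Gamma_*$ with
$$R(\gamma_\pm z)\leq R_*,\qquad t(\gamma_\pm z)\leq t(z)-1,\qquad\pm\big(D(\gamma_\pm z)-D(z)\big)\geq1.$$
\end{lem}
\begin{proof}
By Lemma~\ref{lem:ratio}(1), $\Pr(R(z_n)>R_*)\leq C\rho^n+CR_*^{-\alpha}$ whenever $R(z)\leq R_*$. Choose $R_*$ and then $n$ so that this is at most $\frac1{10}$. By \eqref{eq:doob} and (R2) we may take $n$ so large that, for every $z$ and both signs,
$$\Pr\big(t(z_n)>t(z)-1\big)\leq\tfrac1{10},\qquad\Pr\big(\pm(D_n-D_0)\geq1\big)\geq\tfrac25.$$
Let $\Gamma_*$ be a finite set that contains $\gamma_n\cdots\gamma_1$ with probability at least $\frac9{10}$. For either sign, $\gamma_n\cdots\gamma_1$ has all the required properties with probability at least $\frac1{10}$.
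\end{proof}

Let $M\geq1$ be a bound for the amounts by which elements of $\Gamma_*$ change $t$ and $D$.

\begin{prop}\label{prop:steer}
Let $q:[1,\infty)\to\R$ be a $C^1$ function with $|q'(t)|\leq1/t$. There are states $z^0,z^1,\dots$ in $\Omega$ such that, with $t_k=t(z^k)$,
$$z^{k}\in\Gamma_*z^{k+1},\qquad1\leq t_{k+1}-t_k\leq M,\qquad R(z^k)\leq R_*,$$
$$\big|D(z^k)+\sigma\sqrt{t_k}\,q(t_k)\big|\leq M+1.$$
For $x=X(z^0)$ and $c(T)=\Phi(q(\frac12\log|T|))$ we have $A_T(x)-\mu_{c(T)}\to0$ in the weak-$*$ topology as $|T|\to\infty$.
\end{prop}
\begin{proof}
Let $f(t)=-\sigma\sqrt t\,q(t)$. Since $q(t)=O(\log t)$, we have $f(t)=o(t)$ and $f'(t)\to0$. Let
$$\cS=\{z:t(z)\geq t_*,\ R(z)\leq R_*,\ |D(z)-f(t(z))|\leq M+1\}.$$
We take $t_*$ so large that $|f'|\leq1/M$ on $[t_*,\infty)$ and, using \eqref{eq:SDt}, that $|a||v|\leq\epsilon_0$ on $\cS$.

Let $z\in\cS$ with $t(z)\geq t_*+M$. If $D(z)\geq f(t(z))$ apply $\gamma_-$, and otherwise apply $\gamma_+$. The value of $f(t)$ changes by at most $1$. So the change in $D-f(t)$ lies in $[-M-1,0]$ in the first case and in $[0,M+1]$ in the second. In both cases the new state is in $\cS$, and $t$ has decreased by an amount between $1$ and $M$.

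Let $\cK_k$ be the set of $z^0\in\cS$ with $t(z^0)\leq t_*+M$ for which there are $z^1,\dots,z^k\in\cS$ with $z^j\in\Gamma_*z^{j+1}$ and $t(z^{j+1})\geq t(z^j)+1$ for $j<k$. These sets are nested, and they are compact because $\Gamma_*$ is finite. To see that $\cK_k$ is not empty, start from any state of $\cS$ with $t>t_*+(k+1)M$ and apply the rule above until $t\leq t_*+M$. Choose
$$z^0\in\bigcap_k\cK_k.$$
By K\"onig's lemma $z^0$ begins an infinite chain, which has the stated properties.

Write $z^k=(a^k,v^k)$, and suppose $z^{k-1}=\gamma z^k$ with $\gamma\in\Gamma_*$. By \eqref{eq:equiv},
$$X(z^{k-1})=h_{a^{k-1}}\gamma h_{a^k}^{-1}X(z^k).$$
The matrix here fixes $e_1$ and has norm at most $Ce^{2t_k}$, so it is $u_s$ for some $|s|\leq Ce^{2t_k}$. Summing a geometric series gives
$$x=u_{s_k}X(z^k),\qquad|s_k|\leq Ce^{2t_k}.$$
Given $T$ with $|T|$ large, let $k$ satisfy $e^{2t_{k-1}}<|T|\leq e^{2t_k}$. Then $A_T(x)$ is the average along the horocycle of $X(z^k)$ over the interval with endpoints $s_k$ and $s_k+T$. This interval satisfies the hypotheses of Lemma~\ref{lem:segments} with a fixed $L$. Moreover $q(t_k)-q(\frac12\log|T|)\to0$.

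Any sequence with $|T|\to\infty$ has a subsequence along which $q(t_k)$ converges to some $q_\infty\in[-\infty,\infty]$. Along it the states $z^k$ form a $q_\infty$-sequence, so both $A_T(x)$ and $\mu_{c(T)}$ tend to $\mu_{\Phi(q_\infty)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove (1). Since $\int_1^\infty dt/t=\infty$, there is a $C^1$ function $q$ with $|q'(t)|\leq1/t$ such that the set of limit points of $\Phi(q(t))$ as $t\to\infty$ is $[c_1,c_2]$. (For Theorem~\ref{thm:intro} take $q$ constant.) Proposition~\ref{prop:steer} gives a point $x$ with the required limit measures. If $c_1<1$, one of them has full support, so the orbit of $x$ is dense.

If $c_1=c_2=1$ we let $q$ tend to infinity slowly. Let $O_1,O_2,\dots$ list a countable base of non-empty open subsets of $\cH$, each infinitely often. For each $j$ there is $T_j$ such that $m(z)(O_j)>0$ whenever
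$$t(z)\geq T_j,\qquad R(z)\leq R_*,\qquad|D(z)|\leq(j+1)\sigma\sqrt{t(z)}.$$
Otherwise there would be a $q_\infty$-sequence, with $q_\infty$ finite, along which $m(z)(O_j)=0$, contrary to Proposition~\ref{prop:conv}. We may assume that $T_j$ increases to infinity. Choose $q\geq0$ tending to infinity with $|q'(t)|\leq1/t$ and with $q\leq j$ on $[1,T_j+M]$ for every $j$. For each large $j$ some $t_k$ lies in $[T_j,T_j+M]$, and then $m(z^k)(O_j)>0$. Since $m(z^k)$ is carried by the horocycle of $x$, this horocycle is dense.

We prove (2). Let $a\neq0$ be parallel to a cylinder of $x_0$. By \cite{Ve} there is a unipotent $\gamma\neq1$ in $\Gamma$ that fixes $a$, and whose affine map is a product of Dehn twists about the core curves $\alpha_i$ of the cylinders in this direction, with exponents $n_i$ of one sign. On relative homology classes $e$ we have
$$(\gamma v-v)(e)=\pm\sum_in_i\,v(\alpha_i)\,\langle e,\alpha_i\rangle.$$
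The action of $\gamma$ on $W$ is unipotent, so it fixes some $w\neq0$. Let $v\in V$ be a lift of $w$. Taking $e$ to be Poincar\'e dual to $w$ gives $\sum n_iw(\alpha_i)^2=0$. So every $v(\alpha_i)$ vanishes and $\gamma v=v$.

Now let $z$ be obtained from $(a,v)$ by multiplying the two entries by arbitrary positive numbers. Then $\gamma z=z$, and \eqref{eq:equiv} gives
$$X(z)=u_{be^{2t(z)}}X(z),\qquad\text{where }u_b=k_a\gamma k_a^{-1},\ b\neq0.$$
So $X(z)$ is periodic, and the uniform measure on its horocycle is the average over $[0,|b|e^{2t(z)}]$. The rescaling leaves $R$ unchanged and allows $t$ and $D$ to take any values. We can therefore make these states into a $\Phi^{-1}(c)$-sequence. By Lemma~\ref{lem:segments} the periodic measures converge to $\mu_c$.
\end{proof}

\end{document}
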